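\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eb}{\bar e}
\DeclareMathOperator{\ord}{ord}

\title{An inverse theorem for cliques in generalized Paley graphs below the square root bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q=p^n$ with $n$ larger than an absolute constant. We prove that if the generalized Paley graph $GP(q,d)$ has a clique of size at least $2^{-cn}\sqrt q$, then $q$ is a square, $d$ divides $\sqrt q+1$, and all but logarithmically many vertices of the clique lie on one Baer subline. Here $c>0$ is absolute, and $p$ and $d$ are arbitrary. In fixed characteristic this describes all cliques of size at least $q^{1/2-\delta}$. We classify the maximal cliques in this range and show that their sizes are approximately $\sqrt q,\ \sqrt q/d,\ \sqrt q/d^2,\ldots$. The same structure holds for two sets whose differences lie in a proper multiplicative subgroup. The proof uses Stepanov's method to place the clique on a plane curve of small degree.
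\end{abstract}

\maketitle

\section{Introduction}

In this paper $p$ is a prime, $q=p^n$, and $d\ge2$ is a divisor of $q-1$. We write $H$ for the subgroup of $d$-th powers in $\F_q^*$. When $-1\in H$, the \emph{generalized Paley graph} $GP(q,d)$ is the graph on $\F_q$ in which $x$ and $y$ are adjacent if $x-y\in H$. The case $d=2$ is the Paley graph. We regard a clique as a set of vertices, call it \emph{maximal} if it lies in no larger clique, and write $\omega$ for the clique number.

The classical bound is $\omega(GP(q,d))\le\sqrt q$. Equality holds exactly when $q$ is a square and $d\mid\sqrt q+1$, in which case the subfield $\F_{\sqrt q}$ is a clique \cite{BDR,YipGauss}. Two questions follow. How much smaller are the cliques when this subfield is not available? When it is available, does it explain all the large cliques?

On the first question, Hanson and Petridis \cite{HP} proved $\omega(GP(p,d))\le\sqrt{p/d}+1$. Yip \cite{YipPaley,YipExact} carried their bound over to prime powers, and obtained $\omega(GP(q,d))\le\sqrt{q/d}+\sqrt{q/p}$ for every non-square $q$. Bounds in terms of base-$p$ digit sums appear in \cite{BCCGX}. For fixed $d$, the bounds of \cite{HP,YipPaley,YipExact} save a constant factor.

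On the second question, Blokhuis \cite{Blok} and Sziklai \cite{Sz} showed that the cliques of size $\sqrt q$ are affine images of $\F_{\sqrt q}$. Baker, Ebert, Hemmeter and Woldar \cite{BEHW} constructed maximal cliques of size about $\sqrt q/2$ in the Paley graph, and conjectured that these are the second largest. Related families appear in \cite{GKSV,GMS,GSY}, and Martin and Yip \cite{MY} constructed maximal cliques of size about $\sqrt q/2^j$ for each fixed $j$. All these examples are concentrated on a \emph{Baer subline}, that is, an image of $\F_{\sqrt q}\cup\{\infty\}$ under $PGL_2(\F_q)$. If $\F_q$ is viewed as a plane over $\F_{\sqrt q}$, the Baer sublines are its lines and circles.

Our main result addresses both questions, in a range that extends exponentially far below $\sqrt q$ as $n$ grows.

\begin{thm}\label{thm:clique}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $q=p^n$ with $n\ge n_0$, and let $C$ be a clique in $GP(q,d)$ with $|C|\ge2^{-cn}\sqrt q$. Then $q$ is a square, $d\mid\sqrt q+1$, and there is a Baer subline $L$ such that
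$$|C\setminus L|\le2\log_d\frac{\sqrt q}{|C|}+8.$$
\end{thm}

The constants $c$ and $n_0$ keep this meaning below. They depend on neither $p$ nor $d$. In fixed characteristic the threshold is a power of $q$ with exponent less than $1/2$.

\begin{cor}\label{cor:gap}
Let $\delta=c/\log_2p$ and $n\ge n_0$. Then either $\omega(GP(q,d))=\sqrt q$ or $\omega(GP(q,d))<q^{1/2-\delta}$.
\end{cor}

\begin{proof}
We have $q^{1/2-\delta}=2^{-cn}\sqrt q$. If a clique of at least this size exists, then $q$ is a square and $d\mid\sqrt q+1$ by Theorem~\ref{thm:clique}, so the clique number is $\sqrt q$.
\end{proof}

Theorem~\ref{thm:clique} is precise enough to classify the large maximal cliques. Suppose that $q=Q^2$ and $d\mid Q+1$. For a clique $E\subseteq\F_q\setminus\F_Q$, possibly empty, define the clique
$$C(E)=E\cup\{s\in\F_Q: s-b\in H\text{ for all }b\in E\}.$$
Two operations preserve the size and the maximality of a clique. One is to apply a map $x\mapsto\lambda x+\mu$ with $\lambda\in H$. The other is \emph{inversion}, which replaces a clique $C\ni0$ by $\{0\}\cup\{1/x:x\in C\setminus\{0\}\}$; its use for maximal cliques follows \cite{GMS}. Call two cliques \emph{equivalent} if a sequence of these operations takes one to the other.

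\begin{thm}\label{thm:maximal}
Let $q=Q^2=p^n$ with $n\ge n_0$, and let $d\mid Q+1$. Every maximal clique $C$ of $GP(q,d)$ with $|C|\ge2^{-cn}Q$ is equivalent to $C(E)$ for some $E$ with $|E|\le2\log_d(Q/|C|)+9$. Moreover,
\begin{equation}\label{eq:size}
\Big|\,|C|-\frac{Q}{d^j}\Big|\le3j\sqrt Q
\end{equation}
for an integer $j$ with $0\le j\le|E|$. Conversely, for each $j\ge0$ with $d^j\le Q^{1/4}$, some maximal clique satisfies \eqref{eq:size}.
\end{thm}

Thus the gap predicted in \cite{BEHW} is the first of a long sequence of gaps. For $d=2$ the converse part is a form of the construction in \cite{MY}. The content of the theorem is that there are no other large maximal cliques.

Both theorems come from a statement about two sets, in which we do not assume $-1\in H$. Theorem~\ref{thm:clique} is the case $A=B=C$.

\begin{thm}\label{thm:main}
Let $q=p^n$ with $n\ge n_0$. Let $A,B\subseteq\F_q$ satisfy $A-B\subseteq H\cup\{0\}$ and $|A|,|B|\ge2^{-cn}\sqrt q$. Then $q$ is a square, $d\mid\sqrt q+1$, and there is a Baer subline $L$ such that
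$$|A\setminus L|\le2\log_d\frac{\sqrt q}{|B|}+8,\qquad|B\setminus L|\le2\log_d\frac{\sqrt q}{|A|}+8.$$
\end{thm}

These bounds are sharp up to the additive constant; see Example~\ref{ex:sharp}. The gain in our argument comes from the number of base-$p$ digits of $(q-1)/d$. We therefore obtain nothing for small $n$, and in particular we do not improve the Hanson--Petridis bound for prime fields. We have not tried to optimize $c$ or $n_0$.

\medskip

\textbf{Notation.} For a finite set $S$ in an affine plane, the \emph{Hilbert function} $h_S(t)$ is the dimension of the space of functions on $S$ given by polynomials of total degree at most $t$. If $U$ and $V$ are spaces of functions on the same set, $UV$ is the span of all products. An interval $[\alpha,\beta)$ is an interval of integers. We fix a character $\chi$ of $\F_q^*$ with kernel $H$, and put $\chi(0)=0$.

\textbf{Structure of the paper.} Section~\ref{sec:hilbert} bounds the Hilbert function of a planar copy of $A$, which is the main new step. Section~\ref{sec:curves} deduces that many points of $A$ lie on a Baer subline. Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:maximal} proves Theorem~\ref{thm:maximal}.

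\section{An upper bound on a Hilbert function}\label{sec:hilbert}

In Sections~\ref{sec:hilbert}--\ref{sec:main}, the sets $A$ and $B$ satisfy the hypotheses of Theorem~\ref{thm:main}. Put
$$T=2^{cn},\qquad N=\sqrt q/T,$$
so that $|A|,|B|\ge N$. We take $c$ sufficiently small and then $n_0$ sufficiently large, so that in particular $T\ge2$. We write $Y\lesssim Z$ if $Y\le T^KZ$ for an absolute constant $K$ that does not depend on $c$. Only finitely many such constants occur. We may therefore assume that each bound $Y\lesssim2^{-n/20}\sqrt q$ proved below implies $Y\le N/10$.

Let
$$m=\lceil n/2\rceil,\qquad\nu=p^{2m-n}\in\{1,p\},\qquad u=\lfloor n/8\rfloor,\qquad M=p^{n-m-u},$$
and define
$$\cA=\{(a,a^{p^m}):a\in A\}\subseteq\F_q^2.$$
There are far more than $q^{1/2}$ monomials of degree less than $M$. The next theorem shows that they nevertheless span only a small part of the space of functions on $\cA$.

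\begin{thm}\label{thm:hilbert}
We have $h_{\cA}(M-1)\lesssim2^{-n/20}\sqrt q$.
\end{thm}

We work in the algebra of functions $A\to\F_q$. For $i\ge0$, let $x_i$ be the function $a\mapsto a^{p^i}$, so that $x_{i+n}=x_i$. Let $P_i(t)$ be the space of polynomials in $x_i$ of degree at most $t$.

Call an integer $e$ \emph{admissible} if $0<e<q-1$ and $(q-1)/d$ divides $e$. Then $z^e=1$ for all $z\in H$. Write $e=\sum_{i=0}^{n-1}e_ip^i$ in base $p$, and extend the digits by $e_{i+n}=e_i$. A cyclic shift of the digits of $e$ is again admissible. So is $\eb=q-1-e$, whose digits are $\eb_i=p-1-e_i$. For an interval $I$, let
$$V_e(I)=\operatorname{span}\Big\{\prod_{i\in I}x_i^{j_i}:0\le j_i\le e_i\Big\}.$$
This space has dimension at most $\prod_{i\in I}(e_i+1)$, and it does not change when $I$ is translated by $n$. For $\alpha\le\beta\le\gamma$ we have
\begin{equation}\label{eq:products}
V_e([\alpha,\beta))V_e([\beta,\gamma))=V_e([\alpha,\gamma)),\qquad V_e([\alpha,\beta))V_{\eb}([\alpha,\beta))=P_\alpha(p^{\beta-\alpha}-1).
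\end{equation}
Finally, for an integer $E\ge0$, let $W_\alpha(E)$ be the span of those $x_\alpha^j$ for which $\binom Ej\not\equiv0\pmod p$. By Lucas' theorem, these are the $j$ whose digits are at most the corresponding digits of $E$.

Put $\mu=\lceil2T\sqrt\nu\,\rceil$. Since $p^m=\sqrt{\nu q}$, we have $\mu|B|\ge2p^m$ and $\mu\le3T\sqrt\nu\le p^m$. The following lemma trades half of the digits for the other half.

\begin{lem}\label{lem:transfer}
Let $e$ be admissible, let $\alpha\ge0$, and let $E=\sum_{i=0}^{m-1}e_{\alpha+i}p^i$. Then
$$W_\alpha(E+\mu)\subseteq P_\alpha(\mu)\,P_{\alpha+m}(1)\,V_{\eb}([\alpha+m,\alpha+n)).$$
\end{lem}

\begin{proof}
Let $U$ be the space on the right, and let $I=[\alpha+m,\alpha+n)$. We claim that
\begin{equation}\label{eq:identity}
\big(z^{p^\alpha}\big)^{E+1}=z^{p^{\alpha+m}}\prod_{i\in I}\big(z^{p^i}\big)^{\eb_i}\qquad\text{for all }z\in H\cup\{0\}.
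\end{equation}
Both sides vanish at $z=0$. For $z\in H$, multiply both sides by $\prod_{i\in I}z^{e_ip^i}$. The left side becomes $z^{p^\alpha}z^e=z^{p^\alpha}$, and the right side becomes $z^{p^{\alpha+n}}=z^{p^\alpha}$. This proves the claim.

Fix $b\in B$ and apply \eqref{eq:identity} to $z=a-b$ for all $a\in A$. We find that the function $(x_\alpha-b^{p^\alpha})^{E+1}$ lies in $P_{\alpha+m}(1)V_{\eb}(I)$. Hence
\begin{equation}\label{eq:inU}
(x_\alpha-b^{p^\alpha})^{E+\mu-i}\in U\qquad(0\le i<\mu).
\end{equation}
Let $\ell$ be a linear functional that vanishes on $U$, and consider the polynomial
$$\Phi(Y)=\sum_{j=0}^{E+\mu}\binom{E+\mu}{j}\ell(x_\alpha^j)(-Y)^{E+\mu-j}.$$
Its $i$-th Hasse derivative at $b^{p^\alpha}$ is $(-1)^i\binom{E+\mu}{i}\ell\big((x_\alpha-b^{p^\alpha})^{E+\mu-i}\big)$. By \eqref{eq:inU}, this is zero for $i<\mu$. Thus $\Phi$ has at least $\mu|B|\ge2p^m>E+\mu$ zeros counted with multiplicity, and so $\Phi=0$. It follows that $\ell$ vanishes on $W_\alpha(E+\mu)$.
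\end{proof}

We apply the lemma twice, to overlapping intervals and with complementary exponents.

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Let $k\ge1$ be the least integer with $p^k\ge4\mu$. Put $R=1$ if $k=1$, and $R=p^k$ otherwise. If $k\ge2$, then $p\le p^{k-1}<4\mu\le12T\sqrt p$. In that case $p<144T^2$, and hence $p^k<4\mu p\lesssim1$. So in both cases
$$R\lesssim1,\qquad2^k\lesssim1,$$
and $k<u$ because $c$ is small and $n$ is large.

We first choose $e$. The integer $f=\lfloor d/2\rfloor(q-1)/d$ is admissible, and both $f$ and $q-1-f$ are at most $\frac23(q-1)$. Let $e$ be the cyclic shift of $f$ that moves its $k$ leading digits to the positions $u,\ldots,u+k-1$. Then
\begin{equation}\label{eq:middle}
\sum_{i=0}^{k-1}e_{u+i}p^i\le\frac23p^k,\qquad\sum_{i=0}^{k-1}\eb_{u+i}p^i\le\frac23p^k.
\end{equation}
For every $i$ we have $(e_i+1)(\eb_i+1)\le\big(\frac{p+1}2\big)^2\le\big(\frac{3p}4\big)^2$. Condition \eqref{eq:middle} is symmetric in $e$ and $\eb$, so after exchanging them if necessary we may also assume that
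\begin{equation}\label{eq:small}
\prod_{i=k}^{u-1}(e_i+1)\le\Big(\frac{3p}4\Big)^{u-k}.
\end{equation}

For the first application, let $E=\sum_{i=0}^{m-1}e_ip^i$. By \eqref{eq:small}, one of $e_k,\ldots,e_{u-1}$ is less than $p-1$. Since $\mu<p^k$, adding $\mu$ to $E$ does not change the digits in positions $u$ and higher. Thus $V_e([u,m))\subseteq W_0(E+\mu)$, and Lemma~\ref{lem:transfer} gives
\begin{equation}\label{eq:first}
V_e([u,m))\subseteq P_0(\mu)\,P_m(1)\,V_{\eb}([m,n)).
\end{equation}

For the second application, let $E'=\sum_{i=0}^{m-1}\eb_{u+i}p^i$. By \eqref{eq:middle} and $\mu\le p^k/4$, adding $\mu$ to $E'$ does not change the digits in positions $k$ and higher. If $k=1$, it also does not decrease the lowest digit. In both cases $V_{\eb}([u,u+m))\subseteq P_u(R)W_u(E'+\mu)$. Lemma~\ref{lem:transfer}, applied to $\eb$ with $\alpha=u$, gives
\begin{equation}\label{eq:second}
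V_{\eb}([u,u+m))\subseteq P_u(R+\mu)\,P_{u+m}(1)\,V_e([u+m,u+n)).
\end{equation}

Now we combine these inclusions. By \eqref{eq:products} and \eqref{eq:first},
$$P_u(p^{m-u}-1)=V_e([u,m))\,V_{\eb}([u,m))\subseteq P_0(\mu)\,P_m(1)\,V_{\eb}([u,n)).$$
By \eqref{eq:products}, \eqref{eq:second} and $V_e([n,u+n))=V_e([0,u))$,
\begin{align*}
V_{\eb}([u,n))&\subseteq P_u(R+\mu)\,P_{u+m}(1)\,V_e([u+m,u+n))\,V_{\eb}([u+m,n))\\
&=P_u(R+\mu)\,P_{u+m}(M)\,V_e([0,u)).
\end{align*}
Also $M\le p^{m-u}$ and $P_0(\mu)V_e([0,u))\subseteq P_0(2p^k-1)V_e([k,u))$. Multiplying by $P_{u+m}(M-1)$, we obtain
$$P_u(M-1)\,P_{u+m}(M-1)\subseteq P_m(1)\,P_u(R+\mu)\,P_{u+m}(2M)\,P_0(2p^k-1)\,V_e([k,u)).$$
By \eqref{eq:small}, the space on the right has dimension at most
$$2(R+\mu+1)(2M+1)\cdot2p^k\Big(\frac{3p}4\Big)^{u-k}\lesssim\sqrt\nu\,Mp^u\Big(\frac34\Big)^u=\Big(\frac34\Big)^u\sqrt q\lesssim2^{-n/20}\sqrt q.$$
The space on the left contains every polynomial in $x_u$ and $x_{u+m}$ of total degree less than $M$. The evaluation matrix of the monomials in $(x_u,x_{u+m})$ is the entrywise $p^u$-th power of the evaluation matrix in $(x_0,x_m)$, so the two matrices have the same rank. The theorem follows.
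\end{proof}

\begin{rem}
The polynomial $\Phi$ in Lemma~\ref{lem:transfer} is an auxiliary polynomial of the type used by Hanson and Petridis \cite{HP}. Its binomial coefficients were studied in \cite{YipPaley}, where their vanishing is an obstacle. Here that vanishing is the source of the gain: the space $V_e([0,u))$ has exponentially fewer than $p^u$ dimensions. The same sparsity determines the $p$-rank of Paley graphs \cite{BvE}.
\end{rem}

\section{From the Hilbert function to a Baer subline}\label{sec:curves}

The aim of this section is the following statement.

\begin{prop}\label{prop:subline}
The integer $n$ is even, and some Baer subline contains at least $q^{3/8}$ points of $A$.
\end{prop}

A planar set with a small Hilbert function lies mostly on a curve of small degree. Results of this kind are classical \cite{Davis}, and we prove the version that we need. The last step of the proof is a simple case of a growth bound in \cite{NW}.

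\begin{lem}\label{lem:curve}
Let $S$ be a finite subset of $\overline{\F}_q^{\,2}$, and let $t\ge1$. If $h=h_S(t)<\binom{t+2}2$, then there is a nonzero polynomial of degree at most $2h/t$ that vanishes at all but at most $4h$ points of $S$.
\end{lem}

\begin{proof}
Let $I\ne0$ be the space of polynomials of degree at most $t$ that vanish on $S$. Let $F$ be their greatest common divisor, and let $r=\deg F\le t$. Then
$$h\ge\binom{t+2}2-\binom{t-r+2}2=\frac{r(2t+3-r)}2\ge\frac{rt}2.$$
Let $S'$ be the set of points of $S$ at which $F\ne0$, and assume that $S'$ is not empty. The elements of $I/F$ vanish on $S'$ and have no common factor. Since the field is infinite, two of them are coprime. Let their degrees be $t_1,t_2\le t$. Their homogenizations define a complete intersection in $\PP^2$ with Hilbert series $(1-s^{t_1})(1-s^{t_2})/(1-s)^3$. This scheme imposes independent conditions on forms of each degree at least $t_1+t_2-2$, and hence so does $S'$. Therefore $|S'|=h_{S'}(2t)$.

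Fix a monomial order that refines the degree. Then $h_{S'}(s)$ is the number of standard monomials of degree at most $s$ for the ideal of $S'$. Divisors of standard monomials are standard, and the map $X^iY^j\mapsto X^{\lfloor i/2\rfloor}Y^{\lfloor j/2\rfloor}$ is at most four-to-one. Thus $h_{S'}(2t)\le4h_{S'}(t)\le4h$.
\end{proof}

For $G\in\overline{\F}_q[X,Y]$, let $G^\sigma$ be obtained by raising the coefficients to the power $p^m$, and put $G^*(X,Y)=G^\sigma(Y,X^\nu)$. Call an irreducible $G$ \emph{real} if $n$ is even and $G^*$ is a scalar multiple of $G$. A real polynomial has $\deg_XG=\deg_YG\ge1$. Let $\cA_G$ be the set of zeros of $G$ in $\cA$.

\begin{lem}\label{lem:nonreal}
If $G$ is irreducible and not real, then $|\cA_G|\le(1+\nu)(\deg G)^2$.
\end{lem}

\begin{proof}
Raising $G(a,a^{p^m})=0$ to the power $p^m$ gives $G^*(a,a^{p^m})=0$, because $a^{p^{2m}}=a^\nu$. Let $(r,s)$ be the bidegree of $G$, so that $G^*$ has bidegree $(\nu s,r)$. If $G\nmid G^*$, then B\'ezout's theorem in $\PP^1\times\PP^1$ gives $|\cA_G|\le r^2+\nu s^2$.

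Suppose that $G\mid G^*$. The map $(X,Y)\mapsto(Y,X^\nu)$ is a homeomorphism in the Zariski topology, so the zero set of $G^*$ is irreducible. Hence $G^*$ is a scalar multiple of $G^j$ for some $j\ge1$. Then $\nu s=jr$ and $r=js$, so $\nu=j^2$. As $\nu\in\{1,p\}$, we get $\nu=j=1$. Thus $G$ is real, a contradiction.
\end{proof}

To treat real curves we need Weil's bound in the following form.

\begin{lem}[Weil]\label{lem:weil}
Let $q=Q^2$, and let $\cC$ be a smooth projective geometrically irreducible curve of genus $g$ over $\F_Q$. Let $f$ be a nonzero function in $\F_q(\cC)$, and let $\bar f$ be its conjugate over $\F_Q(\cC)$. Let $\Sigma$ be a finite Galois-stable set of geometric points containing the zeros and poles of $f$ and $\bar f$. If $\ord_Pf+Q\ord_P\bar f\not\equiv0\pmod d$ for some $P\in\Sigma$, then
$$\Big|\sum_{P\in\cC(\F_Q)\setminus\Sigma}\chi(f(P))\Big|\le(2g-2+|\Sigma|)\sqrt Q.$$
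\end{lem}

This is the Riemann hypothesis for curves, applied to the rank one sheaf obtained from $\chi$ and the Lang torsor of the torus $\operatorname{Res}_{\F_q/\F_Q}\mathbb G_m$; see \cite{Del}, and \cite{Katz} for the case of a line. Over $\overline{\F}_q$ the pullback of this torsor is the Kummer covering $y^{q-1}=f\bar f^{\,Q}$. The sheaf is therefore tame, and the hypothesis makes it geometrically nontrivial.

\begin{lem}\label{lem:real}
Let $q=Q^2$, and let $G$ be real with $r=\deg_XG\ge2$. If $|B|\ge2r^2+\sqrt Q+1$, then $|\cA_G|\le10r^2\sqrt Q$.
\end{lem}

\begin{proof}
The closure $Z$ of the curve $G=0$ in $\PP^1\times\PP^1$ is stable under $(X,Y)\mapsto(Y^Q,X^Q)$. This map is the Frobenius of $\operatorname{Res}_{\F_q/\F_Q}\PP^1$. So $Z$ is a curve over $\F_Q$ whose rational points have the form $(a,a^Q)$, and the functions $X$ and $Y$ on it are conjugate. Its arithmetic genus is $(r-1)^2$. Hence $Z$ has at most $(r-1)^2$ singular points, and its normalization $\cC$ has genus at most $(r-1)^2$. Both $X$ and $Y$ have degree $r$ on $\cC$.

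Since $G$ is irreducible, one of its partial derivatives is nonzero. Since $G$ is real, both are. The discriminant of $G$ with respect to $Y$ is therefore a nonzero polynomial in $X$ of degree less than $2r^2$. So we can choose $B'\subseteq B$ of size $k=\lceil\sqrt Q\,\rceil$ such that $G(b,Y)$ has $r$ distinct roots for each $b\in B'$. For such $b$, all zeros of $X-b$ on $\cC$ are simple.

For $b,b'\in B'$, put
$$S(b,b')=\sum_{P\in\cC(\F_Q),\ X(P)\ne\infty}\chi(X(P)-b)\overline{\chi(X(P)-b')}.$$
Fix $b$. As $r\ge2$, there is a point $P_b$ with $X(P_b)=b$ and $Y(P_b)\ne b^Q$. Suppose that $b'\ne b$ and $b'^Q\ne Y(P_b)$, which excludes at most two values of $b'$. Then
$$f=\frac{X-b}{X-b'},\qquad\bar f=\frac{Y-b^Q}{Y-b'^Q}$$
have orders $1$ and $0$ at $P_b$. Together they have at most $4r$ zeros and poles, and $X$ has at most $r$ poles. Lemma~\ref{lem:weil} gives
$$|S(b,b')|\le\big(2(r-1)^2-2+4r\big)\sqrt Q+r\le3r^2\sqrt Q.$$
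For the remaining pairs we use $|S(b,b')|\le|\cC(\F_Q)|\le Q+1+2r^2\sqrt Q$.

The sum of all $S(b,b')$ equals $\sum_P\big|\sum_{b\in B'}\chi(X(P)-b)\big|^2$. Each smooth point $(a,a^Q)\in\cA_G$ with $a\notin B'$ contributes $k^2$ to it. Hence
$$(|\cA_G|-r^2-k)k^2\le3r^2\sqrt Q\,k^2+2k\big(Q+1+2r^2\sqrt Q\big).$$
This gives $|\cA_G|\le3r^2\sqrt Q+5r^2+3\sqrt Q+3\le10r^2\sqrt Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subline}]
Let $h=h_{\cA}(M-1)$. By Theorem~\ref{thm:hilbert}, $h\le N/10$. Since $M\ge q^{3/8}/\sqrt\nu$, we have $h<\binom{M+1}2$. By Lemma~\ref{lem:curve}, all but at most $2N/5$ points of $\cA$ lie on a curve $F=0$ of degree
$$D\le\frac{2h}{M-1}\lesssim2^{-n/20}\sqrt\nu\,q^{1/8}.$$
By Lemma~\ref{lem:nonreal}, the irreducible factors of $F$ that are not real account for at most
$$(1+\nu)D^2\lesssim2^{-n/10}p^2q^{1/4}\le2^{-n/10}\sqrt q$$
points, and so for at most $N/10$. Therefore $F$ has a real factor, and $n$ is even. Write $q=Q^2$, and note that now $\nu=1$.

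We have $D\le q^{1/8}$, so the hypothesis on $|B|$ in Lemma~\ref{lem:real} holds for every factor of $F$. The real factors with $\deg_XG\ge2$ thus account for at most $10D^2\sqrt Q\lesssim2^{-n/10}\sqrt q$ points, and so for at most $N/10$. At least $2N/5$ points remain, and they lie on at most $D$ real factors of bidegree $(1,1)$. One of these factors contains at least $2N/(5D)\ge q^{3/8}$ points of $\cA$.

This factor defines a curve $Y=\gamma(X)$, where $\gamma$ is a M\"obius transformation. Choose $g\in PGL_2(\F_q)$ taking $0,1,\infty$ to three solutions in $\F_q$ of $a^Q=\gamma(a)$. In the variable $s=g^{-1}(a)$ the equation becomes $s^Q=\gamma'(s)$, where $\gamma'$ is a M\"obius transformation fixing $0,1,\infty$. So $\gamma'$ is the identity, and all solutions lie on the Baer subline $g(\PP^1(\F_Q))$.
\end{proof}

\section{The points outside the subline}\label{sec:main}

We now have $q=Q^2$ and a Baer subline $L=g(\PP^1(\F_Q))$ with $|A\cap L|\ge Q^{3/4}$. Each point of $B$ outside $L$ imposes a condition on $A\cap L$, and these conditions are almost independent.

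\begin{lem}\label{lem:outside}
Let $S\subseteq L\cap\F_q$ with $|S|\ge Q^{3/4}$, and let $S'\subseteq\F_q\setminus L$. If $S-S'$ lies in a single coset of $H$, then $|S'|\le2\lceil\log_d(4Q/|S|)\rceil$.
\end{lem}

\begin{proof}
Let $k=\lceil\log_d(4Q/|S|)\rceil\ge1$, and suppose that $|S'|>2k$. The set $g^{-1}(S')$ lies in $\F_q\setminus\F_Q$. So there are $b_0,\ldots,b_k\in S'$ for which the points $t_i=g^{-1}(b_i)$ and their conjugates $t_i^Q$ are all distinct. For $1\le i\le k$, the rational function
$$f_i(s)=\frac{g(s)-b_i}{g(s)-b_0}$$
has a simple zero at $t_i$, a simple pole at $t_0$, and no other zeros or poles. Also $\chi(f_i(s))=1$ whenever $g(s)\in S$. Therefore
$$|S|\le\frac1{d^k}\sum_{0\le j_1,\ldots,j_k<d}\ \sum_{s\in\PP^1(\F_Q)}\chi\big(f_1(s)^{j_1}\cdots f_k(s)^{j_k}\big).$$
If $j_i\ne0$, then the product has order $j_i$ at $t_i$, and its conjugate has order $0$ there. Lemma~\ref{lem:weil}, with $\Sigma=\{t_i,t_i^Q:0\le i\le k\}$, bounds the inner sum by $2k\sqrt Q$. Hence
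$$|S|\le\frac{Q+1}{d^k}+2k\sqrt Q\le\frac{|S|}2+2k\sqrt Q.$$
This is impossible, since $k\le\log_2Q+3$, $|S|\ge Q^{3/4}$, and $Q\ge2^{n_0/2}$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:outside}, applied to $A\cap L$ and $B\setminus L$, gives $|B\setminus L|\le2\log_2Q+8$. Hence $|B\cap L|\ge|B|/2\ge Q^{3/4}$. Applying the lemma to $B\cap L$ and $A\setminus L$, we get
$$|A\setminus L|\le2\lceil\log_d(8Q/|B|)\rceil\le2\log_d(Q/|B|)+8.$$
In particular $|A\cap L|\ge|A|/2$. A third application gives the required bound on $|B\setminus L|$.

It remains to prove that $d\mid Q+1$. Write $g(s)=(g_1s+g_2)/(g_3s+g_4)$, and put
$$S=\{s\in\F_Q:g(s)\in A\},\qquad S'=\{t\in\F_Q:g(t)\in B\}.$$
Both sets have at least $Q^{3/4}-1$ elements. The identity
$$g(s)-g(t)=\frac{(g_1g_4-g_2g_3)(s-t)}{(g_3s+g_4)(g_3t+g_4)}$$
shows that there are functions $\varphi,\psi$ of modulus one with $\varphi(s)\psi(t)\chi(s-t)=1$ for all distinct $s\in S$ and $t\in S'$. If $\chi$ were nontrivial on $\F_Q^*$, the classical bilinear estimate in $\F_Q$ would give
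$$\frac{|S||S'|}2\le\Big|\sum_{s\in S}\sum_{t\in S'}\varphi(s)\psi(t)\chi(s-t)\Big|\le\sqrt{Q|S||S'|}.$$
Then $|S||S'|\le4Q$, which is false. So $\F_Q^*\subseteq H$, which means that $d\mid Q+1$.
\end{proof}

\section{Maximal cliques of generalized Paley graphs of square order}\label{sec:maximal}

In this section $q=Q^2$, $d\mid Q+1$, and $n\ge n_0$. We first check that inversion has the properties stated in the introduction. If a clique contains $0$, then its other elements $x,y$ lie in $H$, and so do $1/x$ and $1/x-1/y=(y-x)/(xy)$. Thus inversion is an involution on the cliques through $0$ that preserves size and inclusion.

For $E\subseteq\F_q\setminus\F_Q$, let $j(E)$ be the number of conjugate pairs $\{b,b^Q\}$ that meet $E$. Let $\mathcal N(E)$ be the set of common neighbours of $E$ in $\F_Q$.

\begin{lem}\label{lem:count}
If $j=j(E)\ge1$, then $\big|\,|\mathcal N(E)|-Q/d^j\big|\le(2j-1)\sqrt Q$.
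\end{lem}

\begin{proof}
For $s\in\F_Q$ we have $s-b^Q=(s-b)^Q$, so $b$ and $b^Q$ have the same neighbours in $\F_Q$. Choose representatives $b_1,\ldots,b_j$ of the pairs. Then
$$|\mathcal N(E)|=\frac1{d^j}\sum_{0\le i_1,\ldots,i_j<d}\ \sum_{s\in\F_Q}\chi\big((s-b_1)^{i_1}\cdots(s-b_j)^{i_j}\big).$$
The term with all exponents zero contributes $Q/d^j$. Lemma~\ref{lem:weil}, with $\Sigma=\{\infty,b_1,b_1^Q,\ldots,b_j,b_j^Q\}$, bounds each other inner sum by $(2j-1)\sqrt Q$.
\end{proof}

Since $|E|\le2j(E)$, it follows that every clique $C(E)$ satisfies \eqref{eq:size} with $j=j(E)$.

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
Let $C$ be a maximal clique with $|C|\ge2^{-cn}Q$, and let $L$ be given by Theorem~\ref{thm:clique}. Translate so that $0\in C\cap L$, and then invert. We obtain a maximal clique $C'$ with at most $|C\setminus L|+1$ points outside the Baer subline $L'=\{1/x:x\in L\}$.

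As $\infty\in L'$, we can write $L'=(y+\lambda\F_Q)\cup\{\infty\}$. This line contains two points of $C'$, and $\F_Q^*\subseteq H$, so $\lambda\in H$. After applying $x\mapsto(x-y)/\lambda$, we may assume that $L'=\F_Q\cup\{\infty\}$. Put $E=C'\setminus\F_Q$. Then $|E|\le2\log_d(Q/|C|)+9$ and $C'\subseteq C(E)$. By maximality, $C'=C(E)$, and \eqref{eq:size} holds with $j=j(E)$.

For the converse, $\F_Q$ is a maximum clique, which settles $j=0$. Let $j\ge1$ and $d^j\le Q^{1/4}$. By Weil's bound over $\F_q$, any $i<j$ vertices have at least $q/d^i-i\sqrt q>Q+j$ common neighbours. So we can greedily choose a clique $E\subseteq\F_q\setminus\F_Q$ with $|E|=j(E)=j$. Extend $C(E)$ to a maximal clique $C$.

Suppose that $C$ contains a point $b\notin\F_Q$ that is not conjugate to a point of $E$ and not in $E$. Then $\mathcal N(E\cup\{b\})=\mathcal N(E)$, and Lemma~\ref{lem:count} gives
$$\frac Q{d^j}-(2j-1)\sqrt Q\le\frac Q{d^{j+1}}+(2j+1)\sqrt Q.$$
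This contradicts $Q/d^j\ge Q^{3/4}$, since $j\le\log_2Q$ and $Q$ is large. Hence $C=C(E')$ for a set $E'$ with $j(E')=j$, and $C$ satisfies \eqref{eq:size}.
\end{proof}

\begin{ex}
Let $j(E)=1$ and $b\in E$. As $s$ ranges over $\F_Q$, the elements $s-b$ represent each nontrivial coset of $\F_Q^*$ exactly once. So $|\mathcal N(E)|=(Q+1)/d-1$, and $C(E)$ has size $(Q+1)/d$ or $(Q+1)/d+1$. These are the cliques constructed in \cite{BEHW,GSY}.
\end{ex}

\begin{ex}\label{ex:sharp}
Let $j\ge1$ with $d^j\le2^{cn-1}$, and let $E\subseteq\F_q\setminus\F_Q$ consist of $j$ conjugate pairs. Put $A=\mathcal N(E)$ and $B=\F_Q\cup E$. Then $A-B\subseteq H\cup\{0\}$, and $|A|=(1+o(1))Q/d^j$ as $n\to\infty$. So the hypotheses of Theorem~\ref{thm:main} hold for large $n$. Two distinct Baer sublines share at most two points, so the subline in that theorem is $L=\F_Q\cup\{\infty\}$. We have
$$|B\setminus L|=2j=2\log_d(Q/|A|)+o(1).$$
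\end{ex}

\end{document}
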